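\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ct}{\operatorname{c.t.}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Nm}{\operatorname{Nm}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Dimers and exact quantization conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the spectrum of the quantum dimer integrable system at large radius, for an arbitrary convex lattice polygon, every Planck constant $\hbar>0$ and all values of the Casimirs. The joint eigenvalues there are simple. They are precisely the solutions of the exact quantization conditions conjectured by Franco, Hatsuda and Mari\~no, written in terms of the quantum periods of the spectral curve.

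To prove this we construct a Baxter operator for every minimal bipartite graph on a torus. Its kernel is a product of double sine functions over the edges. We also show that the quantum periods have Gopakumar--Vafa form with exponentially bounded coefficients. The quantization conditions are therefore given by convergent series of quantum dilogarithms, with no Diophantine restriction on $\hbar$.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{perfect matching} of a graph is a set of edges which covers each vertex once. When the graph is bipartite and drawn on a torus, its perfect matchings are sorted by homology class, and the classes span a convex lattice polygon $N$. Goncharov and Kenyon \cite{GK} showed that the sums over matchings in the interior classes are the Hamiltonians of an integrable system. They quantized it and asked for its spectral decomposition \cite[Problem 1]{GK}.

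Franco, Hatsuda and Mari\~no \cite{FHM} conjectured a formula for the spectrum. It is a system of Bohr--Sommerfeld equations with no error term. Each equation combines a quantum period of the spectral curve with its image under $\hbar\mapsto4\pi^2/\hbar$. We prove, for every polygon, that at large radius these equations are necessary and sufficient.

\subsection{The quantum dimer system}

\subsubsection{Weyl operators}
A \emph{Weyl system} for a real vector space with a skew form $\langle\,,\rangle$ is a family of operators $W(u)=e^{2\pi\hat u}$ with
$$W(u)W(v)=e^{\pi i\langle u,v\rangle}W(u+v).$$
Here $\hat u$ is linear in the complex vector $u$, and selfadjoint when $u$ is real. For $\R^2$ with the form $u\wedge v=u_1v_2-u_2v_1$ we use the system on $L^2(\R)$ given by
\begin{equation}\label{weyl}
W(u)f(x)=e^{2\pi u_1x-\pi iu_1u_2}f(x-iu_2).
\end{equation}
A \emph{test vector} is a vector in the domain of all $W(u)$. For $b>0$ put
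$$\hbar=2\pi b^2,\qquad \kappa=b+b^{-1},\qquad t=-e^{\pi ib^2}=e^{\pi ib\kappa}.$$
A superscript $\vee$ means that $b$ is replaced by $b^{-1}$.

\subsubsection{The Hamiltonians}
Let $\Gamma$ be a minimal bipartite graph on a torus with Newton polygon $N$. Let $\cI$ be the set of interior lattice points of $N$, and assume $g=|\cI|\ge1$. The space $\Lambda=H_1(\Gamma,\R)$ carries the skew form $\varepsilon$ of \cite{GK}. Its kernel has codimension $2g$ and is spanned by the zig-zag loops $\gamma$, whose sum is zero. Write $[u]\in\R^2$ for the class of $u\in\Lambda$ on the torus. Let $M_0$ be the matching at one corner of $N$, and put this corner at the origin.

Fix real numbers $m=(m_\gamma)$ with sum zero. There is a unique irreducible Weyl system for $(\Lambda,\varepsilon)$ with $\hat\gamma=m_\gamma$. It acts on $\cH\cong L^2(\R^g)$. For a lattice point $a\in N$ set
$$H_a=\sum_{[M-M_0]=a}W\bigl(b(M-M_0)\bigr),$$
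the sum being over perfect matchings. For $a\in\partial N$ this is a positive constant $E_a$. For $a\in\cI$ these are the quantum Hamiltonians, which commute on test vectors \cite[\S4.3]{GK}. We take their Friedrichs extensions from the test vectors. We write the eigenvalues of $H_a$ and $H_a^\vee$ as
$$E_a=e^{2\pi bh_a},\qquad E_a^\vee=e^{2\pi h^\vee_a/b}\qquad(a\in\cI),$$
and we also refer to $h\in\R^\cI$ as a joint eigenvalue.

\subsection{The quantum curve and its periods}

Put $\sgn(a)=1$ for $a\in2\Z^2$ and $\sgn(a)=-1$ for all other $a\in\Z^2$. The operators $Z_a=\sgn(a)W(ba)$ on $L^2(\R)$ satisfy $Z_aZ_c=t^{a\wedge c}Z_{a+c}$ and commute with all $Z_c^\vee$. The \emph{quantum curve} is
$$P=\sum_{a\in N\cap\Z^2}E_aZ_a.$$

\subsubsection{Large radius}
Extend $h\in\R^\cI$ by zero to $\partial N$. Suppose that $h$ is generic and that every point of $\cI$ gives a vertex of its concave envelope; such $h$ exist for every $N$. The domains of linearity of the envelope form a triangulation $\cT$. Each triangle either has area $1/2$ and no side on $\partial N$, or has a whole side of $N$ as its base and lattice height one. All $h$ giving the same $\cT$ form an open convex cone $\cC$.

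Put $r=\kappa+|m|$. We say that a statement holds \emph{at large radius} if, for each $\cT$ and each closed cone $\cC'\subset\cC\cup\{0\}$, there is $R$ such that it holds whenever
$$h\in\cC',\qquad |h|\ge Rr.$$
The constant $R$ is independent of $b$ and $m$.

\subsubsection{The periods}
The \emph{quantum A-periods} $s_a=s_a(h;b)$, $a\in\cI$, are defined by
\begin{equation}\label{mirror}
2\pi b\,s_a=\log E_a+\ct\log\Bigl(1+\sum_{c\ne a}\frac{E_c}{E_a}Z_{c-a}\Bigr).
\end{equation}
The logarithm is expanded as a power series, and $\ct$ denotes the coefficient of $Z_0$. This is the quantum mirror map. It converges at large radius.

For $c\in\partial N$ let $s_c$ be the largest of the constants $\widehat{M-M_0}$ with $[M-M_0]=c$. For $a\in\cI$ let $A_a(s,m)$ be the area of the polygon
\begin{equation}\label{hole}
\{p\in\R^2:\ s_a+a\cdot p\ge s_c+c\cdot p\ \text{ for all }c\in N\cap\Z^2\}.
\end{equation}
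At large radius it is a quadratic form in $(s,m)$. Let $L_a$ be twice the total area of the triangles of $\cT$ with vertex $a$.

The logarithm of the monodromy of the formal solution of $P\psi=0$ around (\ref{hole}) is the \emph{quantum B-period}. Its non-polynomial part $\Pi_a(s;b)$ is defined in Section \ref{secB}. It is a formal series whose coefficients have poles at rational $b^2$. Let $\Phi$ be Faddeev's quantum dilogarithm.

\begin{theorem}\label{GV}
There are rational numbers $n^a_{\lambda,j}$, independent of $b$ and indexed by $j\in\Z$ and integral linear forms $\lambda(s,m)$, such that
\begin{equation}\label{gv}
\Pi_a(s;b)=\sum_{\lambda,j}n^a_{\lambda,j}\sum_{k\ge1}\frac{t^{jk}e^{2\pi bk\lambda(s,m)}}{k(t^k-t^{-k})}.
\end{equation}
At large radius the series
\begin{equation}\label{quant}
\cN_a(s)=A_a(s,m)-\frac{L_a}{24}(b^2+b^{-2})+\frac1{2\pi i}\sum_{\lambda,j}n^a_{\lambda,j}\log\Phi\Bigl(\lambda(s,m)+\frac{ij\kappa}2\Bigr)
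\end{equation}
converges absolutely and is continuous in $(s,m,b)$. For Diophantine $b^2$ the last sum equals $\Pi_a(s;b)+\Pi_a(s;b^{-1})$.
\end{theorem}

\subsection{The spectrum}

Our main result is the following.

\begin{theorem}\label{main}
Let $N$ be any convex lattice polygon with an interior lattice point. Let $b>0$ and $m$ be arbitrary. At large radius, $h$ is a joint eigenvalue of the quantum Hamiltonians if and only if
\begin{equation}\label{eqc}
\cN_a\bigl(s(h;b)\bigr)\in\Z+\tfrac12\qquad\text{for all }a\in\cI.
\end{equation}
The eigenspace is one-dimensional. The dual Hamiltonians act on it with the eigenvalue $h^\vee$ given by $s(h^\vee;b^{-1})=s(h;b)$.
\end{theorem}

For example, for the triangle of local $\mathbb P^2$ the first two terms of (\ref{quant}) are $\frac92s^2-\frac18(b^2+b^{-2})$, in agreement with \cite{WZH}.

The next theorem connects the $g$-dimensional spectral problem to the one-dimensional quantum curve. It concerns the whole spectrum.

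\begin{theorem}\label{baxter}
The $2g$ operators $H_a,H_a^\vee$ have a common orthonormal eigenbasis, and their joint spectrum is discrete. For each $b$ there is a dense set of $m$ with the following property. For every joint eigenvalue $(h,h^\vee)$ the equations
\begin{equation}\label{beq}
PQ=0,\qquad P^\vee Q=0
\end{equation}
have a common weak solution $Q\neq0$ such that $W(u)Q\in L^2(\R)$ for all $u$ in the interior of $\frac\kappa2N$.
\end{theorem}

\subsection{Further perspectives}
Three things are not proved here.

1. The conjecture of \cite{FHM} is stated for all eigenvalues. Theorem \ref{main} does not cover the lowest ones, nor directions near the walls of the cones $\cC$.

2. In \cite{FHM} the B-periods are expressed through the refined BPS invariants of the toric Calabi--Yau threefold of $N$. The equality of the two expressions is the mirror symmetry statement of \cite{ACDKV}. It concerns formal series only, and we neither use nor prove it.

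3. We give no closed formula for the eigenvectors.

\subsection{Historical remarks}
Quantization conditions built from quantum periods were proposed by Nekrasov and Shatashvili \cite{NS}. For the non-relativistic Toda chain they were proved by Kozlowski and Teschner \cite{KT}, starting from the Baxter equation \cite{PG}. The dual term was found for genus one in \cite{WZH}, following \cite{GHM}. It was extended to the relativistic Toda chain in \cite{HM} and to all polygons in \cite{FHM}. The formal cancellation of poles for series of the shape (\ref{gv}) is known from these papers and \cite{SWH}.

The closest earlier results concern special polygons. The pair of Baxter equations for the relativistic Toda chain appears in \cite{KLS}. Babelon, Kozlowski and Pasquier constructed its Baxter operator \cite{BKP1} and solved the equations for non-real $\hbar$ \cite{BKP2}; see also \cite{Se2,KaS}. Discreteness of the spectrum was proved for families of one-dimensional mirror curve operators in \cite{KM,LST}.

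Several ideas below are borrowed. Writing a quantum curve as a determinant with one Weyl algebra for each row is due to Sergeev \cite{Se1}. Products of dilogarithms weighted by positive angles are used as in \cite{AK}. The functions on faces in Lemma \ref{trig} and in the Appendix come from the Coulomb gauges of \cite{KLRR}. The comparison of quantum periods at roots of unity with classical periods goes back to \cite{HKT}, and Lemma \ref{frob} is in the spirit of the admissible series of \cite{KoS}.

\subsection{The structure of the paper}
Section \ref{sec2} collects preliminaries. In Section \ref{sec3} we construct the Baxter operator and prove Theorem \ref{baxter}. Section \ref{sec4} defines the B-periods and proves Theorem \ref{GV}. In Section \ref{sec5} we derive (\ref{eqc}) from (\ref{beq}). In Section \ref{sec6} we prove the converse, and simplicity, by deforming $\hbar$ towards zero. The Appendix computes the classical action variables.

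\section{Matchings, Weyl operators and the dilogarithm}\label{sec2}

\subsection{Matchings of a minimal graph}
Shrinking and inserting two-valent vertices does not change the Hamiltonians. So we assume that all black vertices are trivalent \cite[\S2.6]{GK}. Let $\cP$ be the set of positive functions on edges with sum $1$ at each vertex. It is the interior of the convex hull of the perfect matchings. We use two known facts.

\begin{itemize}
\item[(M1)] Every interior point of $N$ equals $[\omega-M_0]$ for some $\omega\in\cP$ with $\omega-M_0\in\ker\varepsilon$ \cite[\S\S3.2.3, 3.5]{GK}. We call such $\omega$ \emph{isoradial}.
\item[(M2)] A side of $N$ of lattice length $\ell$ corresponds to $\ell$ disjoint simple zig-zag loops $\gamma_i$. Call the third edge at a black vertex of $\gamma_i$ \emph{pendant}. For $\omega\in\overline\cP$ the total weight of the pendant edges of $\gamma_i$ is the lattice distance from $[\omega-M_0]$ to the side. Each corner carries one perfect matching. The perfect matchings on the side are obtained from the one at its end by switching along subsets of the $\gamma_i$ \cite[\S\S3.3, 3.4]{Gu}.
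\end{itemize}
Thus the coefficients of $P$ along a side are those of $\prod_i(1+\chi_iX)$, up to a common monomial, where $\chi_i=e^{2\pi bm_{\gamma_i}}$.

Let $\Gamma'$ be the bipartite graph joining each black vertex of $\Gamma$ to its three faces. It is the other resolution of the triple crossing diagram of $\Gamma$ \cite[\S2.3]{GK}, so it is minimal. Its zig-zag loop $\gamma'$ passes through the black vertices of $\gamma$ and the faces between consecutive pendant edges.

\subsection{Domains}
A \emph{generalized vector} is a functional on test vectors. The $W(u)$ act on these by duality, which gives the meaning of a weak solution. We say that $\psi$ \emph{has domain} $D$, an open set of real vectors, if $W(u)\psi$ lies in the Hilbert space for all $u\in D$. Then $W(u)\psi$ is holomorphic for $\Re u\in D$. We use the following standard facts.

First, $e^{-\delta\hat p^2}e^{-\delta\hat x^2}f$ is a test vector. As $\delta\to0$ it tends to $f$ in the graph norm of every $W(u)$ defined on $f$. So the form domain of $H_a$ is the intersection of the domains of the operators $W(b(M-M_0)/2)$. Second, $\log\|W(u)f\|$ is convex in real $u$, by the Cauchy--Schwarz inequality. Third, a bound on $\|W(u)f\|$ for all $u$ near $0$ confines $f$ to a compact subset of the Schwartz space.

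By (M2) the boundary matchings map to $0$ in $\Lambda/\ker\varepsilon$. By (M1), $0$ is interior to the convex hull of the images of all matchings. Hence the form sum $\sum_{a\in\cI}H_a$ has compact resolvent.

\subsection{The quantum dilogarithm}
We refer to \cite{FKV,AK} for the following facts. The function $\Phi$ is meromorphic and invariant under $b\mapsto b^{-1}$. Its poles lie on $i[\kappa/2,\infty)$ and its zeros on $-i[\kappa/2,\infty)$. It tends to $1$ exponentially as $\Re z\to-\infty$, and
\begin{equation}\label{Phi}
\frac{\Phi(z-ib/2)}{\Phi(z+ib/2)}=1+e^{2\pi bz},\qquad
\Phi(z)\Phi(-z)=e^{\pi iz^2+\pi i(b^2+b^{-2})/12}.
\end{equation}
The double sine function $S$ is defined by $\Phi(z)=e^{\pi iz^2/2+\pi i(b^2+b^{-2})/24}S(\frac\kappa2+iz)$. It satisfies
$$S(x+b)=2\sin(\pi bx)S(x),\qquad S(x)S(\kappa-x)=1.$$
The generalized vector $\varphi=1/\Phi$ has domain $0<u_1<u_2<\kappa/2$. Ramanujan's integral reads
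\begin{equation}\label{ram}
\langle\varphi,W(u)\varphi\rangle=S(u_1)S(u_2-u_1)S(\kappa-u_2),\qquad 0<\Re u_1<\Re u_2<\kappa.
\end{equation}

For Diophantine $b^2$ and $\Re z<0$ we have
\begin{equation}\label{logPhi}
\log\Phi(z)=\sum_{k\ge1}\frac{e^{2\pi bkz}}{k(t^k-t^{-k})}+(b\mapsto b^{-1}).
\end{equation}
For all $b$ and $\Re z\le-\kappa$ we have
\begin{equation}\label{Phibound}
|\log\Phi(z)|\le C\kappa(\kappa+|\Im z|)e^{\pi\Re z/\kappa}.
\end{equation}
To see this let $b\le1$. For $|\Im z|\le b/2$, move the contour in
$$\log\Phi(z)=\int_{\R+i0}\frac{e^{-2izw}\,dw}{4w\sinh(bw)\sinh(w/b)}$$
to $\Im w=\pi b/2$. For other $z$, iterate the first relation in (\ref{Phi}).

\section{The Baxter operator of a dimer model}\label{sec3}

\subsection{The definition}
Number the edges at each black vertex $\mathsf b$ cyclically. Let $U_{\mathsf b}$ be the plane $\{y_1+y_2+y_3=0\}$ with the form $y_1y_2'-y_2y_1'$. Then $\Lambda$ is a subspace of $U=\bigoplus U_{\mathsf b}$.

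By \cite[\S8]{GK}, $\varepsilon$ is a sum of local pairings with opposite signs at black and white vertices. The same sum with equal signs is the intersection form of the torus. The local pairing at $\mathsf b$ is half the form on $U_{\mathsf b}$. So, with the appropriate direction of numbering and orientation of $\R^2$,
\begin{equation}\label{forms}
\langle u,v\rangle=\varepsilon(u,v)+[u]\wedge[v]\qquad(u,v\in\Lambda).
\end{equation}
Hence $\mathbf W(u)=W(u)\otimes W([u])$ is a Weyl system for $(\Lambda,\langle\,,\rangle)$ on $\cH\otimes L^2(\R)$. The kernel of this form is $\Lambda_0=\{u\in\ker\varepsilon:[u]=0\}$.

For a function $x$ on edges put $\cS(x)=\prod_{\mathsf e}S(x_{\mathsf e})$. Give the edge of $M_0$ at $\mathsf b$ the number $3$, and use the coordinates $(y_1,y_1+y_2)$ on $U_{\mathsf b}$. Let $\Omega=\bigotimes_{\mathsf b}\varphi$. By (\ref{ram}),
\begin{equation}\label{char}
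\langle\Omega,W(u)\Omega\rangle=\cS(\kappa M_0+u).
\end{equation}
An \emph{angle structure} is a positive function $\theta$ on edges with sum $\kappa$ at each black vertex. For such $\theta$, the vector $\Omega^\theta=W((\theta-\kappa M_0)/2)\Omega$ lies in $\bigotimes_{\mathsf b}L^2(\R)$.

The \emph{Baxter operator} is the following form on test vectors of $\cH\otimes L^2(\R)$:
\begin{equation}\label{rho}
\rho=\int_{\kappa(\omega-M_0)+i\Lambda}\cS(\kappa M_0+u)\,\mathbf W(-u)\,|du|,\qquad\omega\in\cP.
\end{equation}
By Cauchy's theorem it does not depend on $\omega$. A linear symplectic change of variables gives
\begin{equation}\label{split}
\textstyle\bigotimes_{\mathsf b}L^2(\R)=L^2(\Lambda_0^*)\otimes\cH\otimes L^2(\R)\otimes\cH',
\end{equation}
where $\Lambda$ acts by $\mathbf W$ on the fibre over $m|_{\Lambda_0}$. Let $\Omega_m$ be the value of $\Omega$ on that fibre. By (\ref{char}) and Fourier inversion, $\rho$ is a positive multiple of the partial trace of $|\Omega_m\rangle\langle\Omega_m|$ over $\cH'$.

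\subsection{Two trigonometric identities}
Let $\omega$ be a complex function on edges with sum $1$ at every vertex. Set
$$D_a^\pm(\omega)=\sum_{[M-M_0]=a}e^{\pm\pi i\varepsilon(\omega-M_0,M-M_0)}\prod_{\mathsf e\in M}2\sin\pi\omega_{\mathsf e},\qquad
p^\pm(z)=\sum_a\sgn(a)D_a^\pm z^a.$$
Define $\mu\in(\C^*)^2$ by $\mu^a=e^{\pi i[\omega-M_0]\wedge a}$.

\begin{lemma}\label{trig}
i) $p^+(\mu)=0$. \quad ii) $D_a^+=D_a^-$ for all $a$.
\end{lemma}

\begin{proof}
By analyticity we may take $\omega\in\cP$ generic.

i) Give the edges at a black vertex the weights
$$K_1=-2e^{-\pi i\omega_2}\sin\pi\omega_1,\qquad K_2=-2e^{\pi i\omega_1}\sin\pi\omega_2,\qquad K_3=2\sin\pi\omega_3.$$
Their sum is zero. Let $K(z)$ be the resulting matrix, acting on functions on the white vertices of the universal cover which have multiplier $z$. Then $K(1)$ kills the constants.

In the expansion of $\det K(z)$, the term of $M$ has the phase $e^{\pi i\langle\omega-M_0,M-M_0\rangle}$, and a factor $-1$ for each loop of $M-M_0$. These loops are simple and disjoint. Since $M_0$ is alone in its class, none is contractible and no two have opposite classes. So they all have the same primitive class, and the total sign is $\sgn([M-M_0])$. By (\ref{forms}), $\det K(z)=p^+(\mu z)$ up to a monomial.

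ii) The $K_j$ are the sides of a triangle with angles $\pi\omega_j$. Define a unimodular function $\mathsf t$ on the faces of the universal cover by $\mathsf t_l/\mathsf t_r=e^{\pm2\pi i\omega_{\mathsf e}}$, where $l,r$ are the faces to the left and right of $\mathsf e$. For one choice of sign, each row of $K$ is proportional to $(\mathsf t_l-\mathsf t_r)_{\mathsf e}$. The multiplier of $\mathsf t$ is $\mu^{\pm2}$.

Let $K(z)\psi=0$, with $\psi\ne0$ and $z\ne1,\mu^{\mp2}$. The form $\psi_{\mathsf w}(\mathsf t_l-\mathsf t_r)$ on the dual graph is closed. So it has a primitive $F$ with multiplier $z\mu^{\pm2}$. On the faces around a white vertex $\mathsf w$ we have $F=\alpha_{\mathsf w}+\psi_{\mathsf w}\mathsf t$, that is,
$$F/\mathsf t=\psi_{\mathsf w}+\alpha_{\mathsf w}\bar{\mathsf t}.$$
Hence $\alpha$ lies in the kernel of the matrix with the conjugate weights. It is nonzero because $\psi$ is not constant. Thus $p^-(\mu^jz)$ vanishes on the curve $p^+(z)=0$, for an integer $j$ independent of $\omega$.

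For isoradial $\omega$, $p^+$ is the characteristic polynomial of positive weights. It defines a Harnack curve \cite{KOS}, so it has no multiple factor. The same then holds for generic $\omega$, and $p^+(z)$ is proportional to $p^-(\mu^jz)$. At the corners of $N$ we have $D^+_a=D^-_a>0$, since there $M-M_0\in\ker\varepsilon$. As $\mu$ is generic, this forces $j=0$ and $p^+=p^-$.
\end{proof}

\begin{proposition}\label{weak}
As forms on test vectors,
$$\Bigl(\sum_aH_a\otimes Z_a\Bigr)\rho=0,\qquad (H_a\otimes1)\rho=\rho(H_a\otimes1).$$
The same holds with $b$ replaced by $b^{-1}$.
\end{proposition}

\begin{proof}
The first operator is $\sum_M\sgn([v])\mathbf W(bv)$, where $v=M-M_0$. Multiply (\ref{rho}) by the term of $M$ and substitute $u=bv+(\omega-M_0)/b$. Move the contour so that $\Re\omega$ is a fixed point of $\cP$. We have
$$\cS(\kappa M_0+u)=\cS(\omega/b+bM)=\cS(\omega/b)\prod_{\mathsf e\in M}2\sin\pi\omega_{\mathsf e}.$$
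After summing over $M$, the integrand is $\cS(\omega/b)\,p^+(\mu)\,\mathbf W((M_0-\omega)/b)=0$.

Next choose $z_a\in\ker\varepsilon$ with $[z_a]=a$. Up to a constant factor, $H_a\otimes1=\sum\mathbf W(b(v-z_a))$, and $\langle v-z_a,\cdot\rangle=\varepsilon(v,\cdot)$ on $\Lambda$. The same substitution turns the two products with $\rho$ into integrals which differ only by the factors $D_a^+$ and $D_a^-$. Finally, $\rho$ is invariant under $b\mapsto b^{-1}$.
\end{proof}

For test vectors $w,w'\in L^2(\R)$ let $R_{w',w}=\langle w'|\rho|w\rangle$. It is a trace class operator on $\cH$, and $R_{w,w}\ge0$. For isoradial $\omega$ and any $M$, the function $bM+\omega/b$ is an angle structure. Therefore $R_{w',w}$ and its adjoint $R_{w,w'}$ map $\cH$ continuously into the form domain of each $H_a$. By density the second identity of Proposition \ref{weak} extends to the form domain. It follows that $R_{w',w}$ commutes with the selfadjoint operator $H_a$. The same applies to $H_a^\vee$ and to the form sum $\sum_{a\in\cI}H_a$.

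\subsection{Nondegeneracy}

Consider a real vector space $V$ with linear maps to finitely many planes $U_{\mathsf b}$. Suppose each plane comes with three positive angles of sum $\kappa$, and let $\Omega^\theta$ be the corresponding product vector. We call this system of vertices \emph{separating for $V$} if
$$\int_V\alpha(y)W(iy)\Omega^\theta\,dy\ne0\quad\text{for every Schwartz function }\alpha\ne0.$$
Computing the norm of this vector shows that the property depends only on two things: the skew form induced on $V$, and the function $\cS(\theta+iy)$ up to a constant factor.

\begin{lemma}\label{sep}
i) Split a system into two parts. Suppose the first is separating for the image of $V$ in its planes, and the second is separating for the kernel. Then the whole system is separating for $V$.

ii) A single vertex is separating for each of the lines $\{y_j=0\}\subset U_{\mathsf b}$.

iii) Let $\R^k$ map to $k$ planes by $(y_{j+1}-y_j,\,-y_{j+1},\,y_j)$, $j\in\Z/k$. Suppose that $\theta_{j-1,2}+\theta_{j,3}\le\kappa$ for all $j$ and that $\sum_j\theta_{j,1}<\kappa$. Then this system is separating.
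\end{lemma}

\begin{proof}
i) Suppose the integral vanishes, and pair it with a test vector of the second part. By the first hypothesis, the integral for the second part over each coset of the kernel vanishes. By the second hypothesis $\alpha$ vanishes on each coset.

ii) In a suitable representation the line acts by multiplication by characters. The vector is a nonzero analytic function, so it vanishes only on a null set.

iii) The skew form is $\sum_jy_j\wedge y_{j+1}$, and the function is
$$\prod_jS\bigl(\theta_{j,1}+i(y_{j+1}-y_j)\bigr)\cdot\prod_jS(\theta_{j-1,2}-iy_j)S(\theta_{j,3}+iy_j).$$
We realize the same data by another system. Put $\sigma_j=\theta_{0,1}+\dots+\theta_{j,1}$ and $\delta_j=\kappa-\theta_{j-1,2}-\theta_{j,3}$. For $1\le j<k$ take a vertex with angles $(\theta_{j,1},\kappa-\sigma_j,\sigma_{j-1})$ and map $(y_{j+1}-y_j,\,y_0-y_{j+1},\,y_j-y_0)$. These vertices give the skew form. By $S(x)S(\kappa-x)=1$ they also give the first product, up to a constant. For each $j$ with $\delta_j>0$ take a vertex with angles $(\delta_j,\theta_{j-1,2},\theta_{j,3})$ and map $(0,-y_j,y_j)$. These give the second product. There is at least one of them, since $\sum\delta_j=\sigma_{k-1}$.

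Now apply i) and ii) to the vertices of the first kind, in the order $j=k-1,\dots,1$. This reduces $V$ to the line $y_0=\dots=y_{k-1}$. A vertex of the second kind is separating for that line.
\end{proof}

\begin{proposition}\label{inj}
For each $b$ and a dense set of $m$, the operators $R_{w,w}$ have no common kernel.
\end{proposition}

\begin{proof}
The common kernel consists of the $\Psi$ with $\langle\Psi|\Omega_m\rangle=0$. Only $m|_{\Lambda_0}$ matters, since the other two parameters merely rescale the $H_a$. Suppose that the kernel is nonzero for all $m$ in an open subset of $\Lambda_0^*$. Let $V\subset\Lambda$ be the space of cycles $y=\sum_fy_f\,\partial f$, the sum being over faces.

\emph{Step 1.} The form sum $\sum H_a$ has compact resolvent, and it is a holomorphic family of type (B) in $m$. The common kernel reduces it, so it contains an eigenvector. By Baire's theorem, for $m$ in a smaller open set the kernel meets the range of one holomorphic family of finite rank spectral projections. Near a point of constant rank we obtain a holomorphic family of nonzero functionals $\langle\Psi_m|$ which kill $\Omega_m$, with $\Psi_m$ in the form domain.

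These functionals kill $\Omega_m^{\kappa\omega}$ for every isoradial $\omega$, since changing $\omega$ acts only on the factor $L^2(\R)$. For small $u\in U$, the operator $W(u)$ acts in (\ref{split}) by a small imaginary shift of $m$, a small Weyl operator on $\cH$, and operators which do not affect the annihilation. We can compensate for the first two by changing $\Psi_m$.

Take a test vector $f\neq0$ and multiply $|f\rangle\langle\Psi_m|$ by a smooth cutoff in $m$. This operator has a Schwartz symbol on $V$. So there is $\delta>0$ with the following property. If an angle structure $\theta$ is within $\delta$ of $\kappa\omega$ for some isoradial $\omega$, then
\begin{equation}\label{kill}
\int_V\alpha(y)W(iy)\Omega^\theta\,dy=0
\end{equation}
for a nonzero Schwartz function $\alpha$, which depends continuously on $\theta-\kappa\omega$ in the $\delta$-ball.

\emph{Step 2.} Fix a side of $N$ with loops $\gamma_1,\dots,\gamma_\ell$. Take $\omega$ isoradial with class very near this side. By (M2) the pendant weights of all $\gamma_i$ are small. At each black vertex of $\gamma_1$, move the whole pendant angle of $\kappa\omega$ to an adjacent edge. Call the result $\theta$. By continuity (\ref{kill}) holds for this $\theta$ in the sense of tempered distributions.

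At these vertices give the pendant edge the number $1$. Then the factors of $\Omega^\theta$ are bounded functions $1/\Phi(x-i\theta_2/2)$, which tend to $1$ at $-\infty$. The unitary group $W(i\R\gamma_1)$ translates them all in the same direction. By (\ref{forms}) it commutes with $W(iV)$. So in (\ref{kill}) we may replace these factors by the constant $1$.

Now $W(iy)1$ is a character whose frequency is the value of $y$ on the pendant edge. Take the Fourier transform. We conclude that the black vertices outside $\gamma_1$ are not separating for
$$V_1=\{y\in V:\ y_f=0\text{ for the faces }f\text{ on }\gamma_1'\}.$$

\emph{Step 3.} We show that they are separating. Apply (M2) to $\Gamma'$, and let $M'$ be a perfect matching on the side of the loops $\gamma_i'$. Call a \emph{block} either one of $\gamma_2',\dots,\gamma_\ell'$, or an edge of $M'$ on none of the $\gamma'_i$. Say that a block \emph{waits for} a block, possibly itself, if a black vertex of the first is joined to a face of the second by an edge of $\Gamma'$ which lies in no block.

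A cycle of this relation would give an $M'$-alternating loop which avoids $\gamma_1'$ and uses such an edge. Switching along it gives a perfect matching which uses no pendant edge of $\gamma_1'$ but is not in the list of (M2). So there is no cycle. Order the blocks so that each waits only for earlier ones.

We treat the blocks in this order by Lemma \ref{sep}\,i). When we reach a block, $y_f$ has been set to zero on all faces adjacent to it except its own. For an edge of $M'$ we apply Lemma \ref{sep}\,ii). For a loop $\gamma_i'$ we apply Lemma \ref{sep}\,iii). Its first hypothesis holds because the two edges concerned meet at a white vertex of $\Gamma$. Its second holds because the pendant weights are small. In the end $V_1$ is reduced to $0$. This contradicts Step 2.
\end{proof}

\subsection{The eigenbasis and the Baxter equations}

\begin{proof}[Proof of Theorem \ref{baxter}]
Let $m$ be as in Proposition \ref{inj}. A rapidly convergent positive combination of the $R_{w,w}$ is compact and injective, and commutes with all $H_a,H_a^\vee$. Its eigenspaces are finite-dimensional and invariant. The Hamiltonians commute on them because they commute on test vectors. This gives the eigenbasis. Discreteness follows from the compactness of the resolvent of $\sum H_a$. For the remaining $m$ both statements follow from Lemma \ref{cont} below.

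Let $\Psi$ be a joint eigenvector. Choose $w$ with $R_{w,w}\Psi\ne0$, and put $Q=\langle\Psi|\rho|\Psi\otimes w\rangle$. Then $Q\ne0$. By (M1) its domain contains the interior of $\frac\kappa2N$. Approximate $\Psi$ by test vectors in the form norms. The first identity of Proposition \ref{weak} and its dual then give (\ref{beq}).
\end{proof}

\begin{lemma}\label{cont}
For all $(b,m)$ the operators $H_a,H_a^\vee$ commute strongly. For a compactly supported continuous function $F$ on $\R^g$ or $\R^{2g}$, the operator $F(H)$ or $F(H,H^\vee)$ is norm continuous in $(b,m)$.
\end{lemma}

\begin{proof}
The quadratic forms are continuous in $(b,m)$ on the test vectors, which are a common core. Pairing with test vectors shows that the forms are jointly lower semicontinuous in $(b,m)$ and the weak topology. This is Mosco convergence, so the resolvents are strongly continuous. Commutativity therefore extends from a dense set of $m$. The operators in question and their adjoints are strongly continuous. Locally in $(b,m)$ they map the unit ball into a fixed compact set. Such a family is norm continuous.
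\end{proof}

\section{Quantum periods}\label{sec4}

\subsection{Tame series}
Let $C(h)$ be the corner locus of the function $\max_a(h_a+a\cdot p)$, with $h=0$ on $\partial N$. For $h\in\cC$ it is a trivalent graph. It has a vertex $p_\tau$ for each triangle $\tau$ of $\cT$, a bounded edge $e^*$ for each interior edge $e$, a ray for each side of $N$, and a hole for each $a\in\cI$. By compactness it is enough to work near one ray of $\cC$. So we fix $h^0\in\cC$ with $|h^0|=1$. In this section $p_\tau$ and $e^*$ refer to $C(h^0)$.

Treat $t$, the $\chi_\gamma$ and the $E_a$ $(a\in\cI)$ as variables. Let $\mathbf A$ be the span of the $Z_v$ over the rational Laurent polynomials in them. The \emph{size at $p$} of a monomial $t^j\chi^kE^dZ_v$ is $d\cdot h^0+v\cdot p$. A series $\sum_nf_n$ with $f_n\in\mathbf A$ is \emph{tame at $p$} if:
\begin{itemize}
\item $f_n$ has degree $O(n)$ in $\chi,E,Z$, and its degree in $t$ is polynomially bounded;
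\item the sum of the absolute values of its coefficients is $e^{O(n)}$;
\item its monomials have size at most $-cn+O(1)$, for some $c>0$.
\end{itemize}
A series tame at $p$ is tame near $p$. The sum of absolute values does not see powers of $t$. So the method of majorants applies as in the commutative case: tameness is preserved by products, and by inversion and substitution of tame perturbations of the identity.

For $B\subset\R^2$, say that $\sum c_uW(u)$, with $u$ real, \emph{converges on $B$} if $\sum|c_u|\sup_Be^{2\pi u\cdot p}<\infty$. Such series form a Banach algebra. Suppose that $h/|h|$ is near $h^0$ and $|h|\ge Rr$ with $R$ large. Since $b\ge1/\kappa$, a series tame at $p$ then converges on a disc of radius $c'|h|$ about $|h|p$, uniformly in $b$ and $m$.

For example, the logarithm in (\ref{mirror}) is tame inside the hole of $a$. Put $T_a=e^{2\pi bs_a}$ for $a\in\cI$ and $T_a=E_a$ for $a\in\partial N$. The change of variables $E\leftrightarrow T$ is tame.

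Let $\mathfrak g$ be the Lie algebra of elements $\xi\in\mathbf A\otimes\mathbb Q(t)$ without constant term such that $[\xi,\mathbf A]\subset\mathbf A$. It is spanned by the elements $Z_v/(t^{\gcd(v)}-t^{-\gcd(v)})$, $v\ne0$. Let $\delta_v$ be the corresponding derivations. Then $\delta_vZ_u$ is $Z_{u+v}$ times a sum of at most $|u\wedge v|/\gcd(v)$ signed powers of $t$.

\subsection{Normal forms}
Let $\sigma$ be a triangle or an interior edge of $\cT$. Put $P_\sigma=\sum_{a\in\sigma}T_aZ_a$. Below, ``tame'' means tame at $p_\tau$ if $\sigma=\tau$, and at all interior points of $e^*$ if $\sigma=e$.

\begin{proposition}\label{nf}
There is an element $G_\sigma$, the exponential of a series in $\mathfrak g$ with terms of negative size, such that
$$G_\sigma^{-1}PG_\sigma=U_\sigma P_\sigma.$$
The series $U_\sigma^{\pm1}$ and the conjugations by $G_\sigma^{\pm1}$ are tame. For Diophantine $b^2$ the series $G_\sigma^{\pm1}$ themselves converge, on discs independent of the Diophantine constants.
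\end{proposition}

\begin{proof}
Multiply $P$ on the left by a monomial, change the basis of the lattice, and rescale the generators $X,Y$ by monomials. We get $P_0+P_1$, where $P_1$ has negative size and $P_0$ is one of
$$1+Y,\qquad 1+X+Y,\qquad \textstyle\prod_{i=1}^\ell(1+\chi_iX)+Y.$$
The third form is used when $\sigma$ has a side on $\partial N$. In that case $P_1$ contains only positive powers of $Y$.

\emph{The linear problem.} Given $f$, we solve $f+\delta(P_0)=uP_0$. Here $u\in\mathbf A$, and $\delta$ is a combination of the two scaling derivations and of the $\delta_v$ with $v$ parallel to a side of $\sigma$. We reduce monomials modulo $\mathbf AP_0$, and omit signs and powers of $t$.

In the first case replace $Y^{\pm1}$ by $1$. The remaining $X^k$ are removed by $\delta_{(k,0)}$, or by scaling $Y$ if $k=0$. Give $Z_v$ the weight $|v_1|+|v_2|$.

In the third case $f$ has only positive powers of $Y$. Lower them to the first power. The remaining $X^kY$ are removed by the same derivations. Give $Z_v$ the weight $|v_1|+(2\ell+1)|v_2|$.

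In the second case put $x_1=X^{-1}$, $x_2=XY^{-1}$, $x_3=Y$, and let the weight be the word length in these. Every monomial involves at most two of them. The relations
$$x_1x_3\equiv x_1+1,\qquad x_1x_2\equiv x_2+1,\qquad x_2x_3\equiv x_3+1$$
reduce it to pure powers. The derivations with exponents $x_1^k,x_2^k,x_3^k$ send $P_0$ to $x_1^k+x_1^{k-1}$, $x_2^k$ and $x_3^{k+1}+x_3^k$. The scalings remove $1$ and $x_3$.

In all cases give $\chi_\gamma^{\pm1}$ weight one. Each step replaces a monomial by a bounded number of monomials of smaller weight. So $\delta$ and $u$ are bounded linear functions of $f$ in the algebra norm $\|f\|=\sum|\text{coefficient}|K^{\text{weight}}$, for large $K$. Their weights exceed that of $f$ by at most a constant, and sizes are preserved. Moreover
\begin{equation}\label{der}
\|\delta(f')\|\le Cn\|f\|\,\|f'\|\qquad\text{if $f'$ has weight at most }n.
\end{equation}

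\emph{The nonlinear problem.} We use Moser's homotopy method. We seek power series in $\nu$, an automorphism $\Theta$ and a unit $U$, with $\Theta(P_0+\nu P_1)=UP_0$. Write $\partial=\nu\partial_\nu$. It suffices to solve
$$f=\nu U^{-1}\Theta(P_1),\qquad\partial\Theta=\delta\circ\Theta,\qquad\partial U=\delta(U)+Uu,$$
with $\delta,u$ obtained from $f$ as above. This is a recursion. Its terms of order $n$ have weight $O(n)$, degree $O(n^3)$ in $t$, and size at most $-cn+O(1)$.

The factor $n$ in (\ref{der}) is cancelled by the factor $n$ from $\partial$. Let $\mathsf M(\nu)$ be the generating series of the norms of the terms of positive order in $U$, $\Theta(P_1)$, $\Theta(X^{\pm1})$ and $\Theta(Y^{\pm1})$. Then $\mathsf M$ is majorized by $C\nu(1+\mathsf M)^2/(1-\mathsf M)$. So it converges near $0$, and setting $\nu=1$ gives tame series.

The automorphism $\Theta$ is a scaling composed with conjugation by an element $G_\sigma$ as in the statement. This element solves a linear differential equation in $\nu$. The coefficient of order $n$ in the equation has denominators $t^k-t^{-k}$ with $k=O(n)$. For Diophantine $b^2$ they cost only a power of $n$, which gives the convergence.

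It remains to identify the rescaled $P_0$ with $P_\sigma$. Let $a$ be a vertex of $\sigma$. Move $p$ slightly into the region where the monomial $a$ is largest. Since $\ct$ is a trace, $\ct\log$ is additive on products. Thus $\ct\log(Z_a^{-1}P)$ is unchanged when $P$ is conjugated by $G_\sigma$, and a factor $U$ adds a constant independent of $a$. For $P$ this quantity is $\log T_a$. For an element supported on $\sigma$ it is the logarithm of the coefficient of $Z_a$. So the rescaled $P_0$ is a scalar multiple of $P_\sigma$, and we absorb the scalar into $U_\sigma$.
\end{proof}

Let $e$ be an interior edge of a triangle $\tau$. The first case of this construction, applied to $P_\tau$, gives $D_{\tau,e}$ with $D_{\tau,e}^{-1}P_\tau D_{\tau,e}=UP_e$. All exponents in $\log D_{\tau,e}$ point strictly from $e$ into $\tau$. This normal form is tame on the whole open ray from $p_\tau$ along $e^*$.

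\subsection{The B-periods}\label{secB}
At a point $p\in e^*$ close to $p_\tau$ all three normal forms are tame. Put $\Xi=G_e^{-1}G_\tau D_{\tau,e}$. Then $P_e\Xi$ is a left multiple of $P_e$. Let $1_e$ be the generator of the completion of $\mathbf A/\mathbf AP_e$. The kernel of $P_e$ on this module consists of the scalar multiples of $1_e$. Hence
\begin{equation}\label{beta}
\Xi\cdot1_e=e^{\beta_{\tau,e}}\,1_e
\end{equation}
for a scalar series $\beta_{\tau,e}$. The element $G_e1_e$ is the formal WKB solution of $P\psi=0$ along $e^*$, and (\ref{beta}) continues it through the vertex. We define
\begin{equation}\label{Pi}
\Pi_a=\sum_{\tau\ni a}(\beta_{\tau,e'}-\beta_{\tau,e}),
\end{equation}
where $e,e'$ are the sides of $\tau$ at $a$, in clockwise order. We regard $\Pi_a$ as a series in $T,\chi$. Its coefficients are rational in $t$, and they do not depend on $h^0$ or $p$.

\begin{lemma}\label{simple}
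The coefficient of $e^{2\pi b\lambda(s,m)}$ in $\Pi_a$ vanishes unless $\lambda(h^0,0)\le-c|\lambda|$. It has the form $\sum_{k\le C|\lambda|}c_k(t)/(t^k-t^{-k})$. The $c_k$ are Laurent polynomials of degree polynomial in $|\lambda|$, with coefficients $e^{O(|\lambda|)}$.
\end{lemma}

\begin{proof}
Let $\partial$ now multiply each monomial in $t,\chi,T,Z$ by its size at $p$. It preserves $\mathbf AP_e$. So $\Xi^{-1}\partial\Xi$ acts on $1_e$ by $\partial\beta_{\tau,e}$. This element is a series in $\mathfrak g$. The derivation which it defines is $\operatorname{Ad}_\Xi^{-1}\circ\partial\circ\operatorname{Ad}_\Xi-\partial$, which is tame.

We recover its coefficients in the basis $\delta_v$ from its values on $X$ and $Y$. This takes an exact division by some $t^k-t^{-k}$, which increases the norm of a Laurent polynomial at most by a factor of the order of its degree. So these coefficients form a tame series. Apply the element to $1_e$ and divide by the sizes.
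\end{proof}

\subsection{Roots of unity}

\begin{lemma}\label{frob}
If $\zeta^2$ has order $k$, then $\Pi_a(T,\chi;t)-\frac1k\Pi_a(T^k,\chi^k;t^k)$ is regular at $t=\zeta$.
\end{lemma}

\begin{proof}
The construction of $\Pi_a$ has a classical version. Take a commutative torus with the bracket $\{Z_u,Z_v\}=c\,(u\wedge v)Z_uZ_v$, and let Hamiltonians without constant term replace $\mathfrak g$. Suppose we are given $G_\sigma$ and $D_{\tau,e}$ with the properties above. The Hamiltonian $\log\Xi$ preserves the curve $P_e=0$, so it is constant on it. These constants define $\Pi_a^{\rm cl}$ by (\ref{Pi}).

The result does not depend on the choices. Two choices of $G_\sigma$ differ by a Hamiltonian which is constant on $P_\sigma=0$. This constant enters (\ref{Pi}) twice with opposite signs, or not at all. Two choices of $D_{\tau,e}$ differ by a Hamiltonian whose exponents point into $\tau$, so its constant is zero. Note also that $\Pi_a^{\rm cl}$ is inversely proportional to $c$.

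At $t=\zeta$ the algebra $\mathbf A$ is an Azumaya algebra of degree $k$. Let $\Nm$ be its reduced norm. The map $Z_v\mapsto\Nm Z_v$ identifies the commutative algebra $\mathbf A|_{t=\zeta^k}$ with the centre. For primitive $v$ we have $\Nm(1+xZ_v)=1+x^k\Nm Z_v$. So $\Nm P$ is a curve with polygon $N$ and Casimirs $\chi^k$. Likewise $\Nm P_\sigma$ is the model with parameters $T^k,\chi^k$, since all lattice points of $\sigma$ lie on its sides.

The centre has the Poisson bracket $\lim[\,,]/(t^k-t^{-k})$. This is $k$ times the bracket which the same rule gives at the point $t=\zeta^k=\pm1$. For $\xi\in\mathfrak g$ put $\res_\zeta\xi=(t^k-t^{-k})\xi|_{t=\zeta}$. The spanning set of $\mathfrak g$ shows that $\res_\zeta\xi$ is central, and that it is the Hamiltonian of the derivation induced by $\xi$ on the centre. So $\res_\zeta$ is a homomorphism of Lie algebras.

Automorphisms commute with $\Nm$. Hence $\res_\zeta$ turns our $G_\sigma,D_{\tau,e}$ into classical normal forms for $\Nm P$, whose A-periods are therefore $T^k$. The centre acts on $1_e$ by restriction to the curve $\Nm P_e=0$. So $\res_\zeta\Pi_a=\Pi_a^{\rm cl}$ for $\Nm P$. The same argument at $t=\zeta^k$, with parameters $T^k,\chi^k$, computes the same classical period with a bracket $k$ times smaller. The poles are simple by Lemma \ref{simple}, and the lemma follows.
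\end{proof}

\begin{proof}[Proof of Theorem \ref{GV}]
Write $\Pi^{(k)}=\frac1k\Pi_a(T^k,\chi^k;t^k)$ and $f=\sum_k\mu(k)\Pi^{(k)}$, where $\mu$ is now the M\"obius function. Let $\zeta^2$ have order $n>1$. By Lemma \ref{frob} at $\zeta^k$, the series $\Pi^{(k)}$ and $\Pi^{(\operatorname{lcm}(k,n))}$ have the same polar part at $\zeta$. The sum of $\mu(k)$ over all $k$ with given $\operatorname{lcm}(k,n)$ is zero, as one sees by inserting or removing a prime factor of $n$. So $f$ is regular at $\zeta$, and we can write
$$(t-t^{-1})f=\sum_{\lambda,j}n^a_{\lambda,j}\,t^je^{2\pi b\lambda}$$
with finitely many $j$ for each $\lambda$. M\"obius inversion gives (\ref{gv}).

Expand the denominators of Lemma \ref{simple} in powers of $t$. Since the degrees are polynomially bounded, we get $\sum_j(1+|j|)|n^a_{\lambda,j}|\le C^{|\lambda|}$. At large radius $\lambda(s,m)\le-c|\lambda||s|$ for the $\lambda$ which occur. Now (\ref{Phibound}) gives uniform convergence, and (\ref{logPhi}) gives the last statement.
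\end{proof}

The same estimate bounds the series in (\ref{quant}) by $O(\kappa^2)$ for complex $s$ within distance $c|s|$ of the real region.

\section{From the Baxter equations to the quantization conditions}\label{sec5}

In this section we prove the following half of Theorem \ref{main}.

\begin{proposition}\label{nec}
Let $(h,h^\vee)$ be a joint eigenvalue, with $h$ at large radius. Then (\ref{eqc}) holds, and $s(h^\vee;b^{-1})=s(h;b)$.
\end{proposition}

By Lemma \ref{cont} and Theorem \ref{GV} it is enough to treat a dense set of $(b,m)$, with a uniform $R$. So we assume that $b^2$ is Diophantine and that Theorem \ref{baxter} provides a solution $Q$.

Choose an oriented basis of $\Z^2$ in which the lattice points of $N$ have distinct second coordinates. A change of basis is implemented by a metaplectic operator. Write $p=(\xi,\eta)$. No edge of $C(h)$ is now vertical.

\subsection{Components of a solution}
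By its domain, $Q$ is a holomorphic function on a horizontal strip. The width of the strip is $\kappa/2$ times the height of $N$. Since $\min(b,b^{-1})<\kappa/2$, one of the equations (\ref{beq}) holds pointwise there. Its top and bottom coefficients are monomials. So it continues $Q$ to an entire function, of at most exponential growth in each horizontal strip. Shifting contours against Gaussians shows that the other equation then holds pointwise too.

Let $I$ and $J=[\eta_-,\eta_+]$ be intervals. A function on the strip $\Re x\in I$ has \emph{type $J$} if
$$|f(\xi-iu)|\le C\exp\bigl(2\pi\max(\eta_-u,\eta_+u)\bigr).$$
Series which converge on $I\times J$ act on such functions by (\ref{weyl}). On a box at distance at least $Cr$ from $C(h)$, one monomial of $P$ dominates, and $P$ is inverted by a geometric series. So $P$ has no nonzero solution of the corresponding type. The same holds for $P^\vee$ and $C(h^\vee)$.

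Suppose that $P$ is invertible in this way on $I\times\{\eta_+\}$ and on $I\times\{\eta_-\}$, with inverses $P_\pm^{-1}$. Let $\mathbf 1_+(u)$ be a smooth step function, equal to $1$ for $u\ge1$ and to $0$ for $u\le0$. For a holomorphic solution of $Pf=0$ on the strip, put
\begin{equation}\label{comp}
f^J=(P_+^{-1}-P_-^{-1})P(\mathbf 1_+f).
\end{equation}
The function $P(\mathbf 1_+f)$ has bounded support in $u$. So $f^J$ has type $J$, and $Pf^J=0$.

The operator $(P_+^{-1}-P_-^{-1})P$ kills functions with bounded support in $u$, and it commutes with $\bar\partial$ and $P^\vee$. Hence $f^J$ is holomorphic, and $P^\vee f=0$ implies $P^\vee f^J=0$. The construction is additive in $J$. If $f$ has type $J$ then $f^J=f$, and if $f$ has a type disjoint from $J$ then $f^J=0$. The equation $Pf=0$ itself shows that $f$ has some type.

Thus $Q$ is the sum of components attached to the pieces of $C(h)$ above $I$. We get a function $Q_e$ along each edge or ray. Near each vertex we get a function $Q_\tau$. On either side of the vertex, $Q_\tau$ is the sum of the components of the legs on that side.

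\begin{lemma}\label{leg}
If the component of $Q_\tau$ on one of its three legs vanishes, then $Q_\tau=0$. The same holds for solutions of $P_\tau$.
\end{lemma}

\begin{proof}
This is clear if the leg is alone on its side. Otherwise choose a point on each of the other two legs, at distance $c|h|$ from the vertex. On the vertical line in the $x$-plane corresponding to either point, $Q_\tau$ has type within $O(r)$ of the height of the point. Divide $Q_\tau$ by $\exp(2\pi i\int^x\eta\,d\xi)$, where $\eta(\xi)$ is the chord joining the two points. Apply the Phragm\'en--Lindel\"of principle in the two vertical half-strips. It shows that in between the type is within $O(r)$ of the chord. But the midpoint of the chord is at distance $c'|h|$ from $C(h)$.
\end{proof}

Since $C(h)$ is connected and $Q\ne0$, all the $Q_e$ are nonzero.

\begin{lemma}\label{dual}
We have $|h^\vee-h|=o(|h|)$ as $|h|/r\to\infty$.
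\end{lemma}

\begin{proof}
Since $P^\vee Q_e=0$, the curve $C(h^\vee)$ passes within $O(r)$ of every point of $C(h)$. Rescale by $|h|$ and pass to a subsequence along which $h/|h|\to h^0$. We may assume that the functions $\max_a(h_a^\vee/|h|+a\cdot p)$, normalized by additive constants, converge. The corner locus of the limit contains $C(h^0)$.

So each of the $g$ holes of $C(h^0)$ contains a bounded domain of linearity of the limit. The exponent of such a domain is interior to the convex hull of the exponents which survive. Hence the boundary exponents survive, no normalization is needed, and each hole is a single domain. Therefore the limit equals $\max_a(h^0_a+a\cdot p)$ outside the holes.

The gradient of the latter function jumps by a primitive vector across each bounded edge. So the difference of the two functions is convex. It has compact support, so it is zero.
\end{proof}

Proposition \ref{nf} therefore applies to $P$ and $P^\vee$ on the same boxes. Put $\mathbf G_\sigma=G_\sigma G_\sigma^\vee$ and $\mathbf D_{\tau,e}=D_{\tau,e}D_{\tau,e}^\vee$. Then $\mathbf G_\sigma^{-1}Q_\sigma$ is killed by $P_\sigma$ and by $P_\sigma^\vee$.

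\subsection{The edges}
Fix $a\in\cI$. The operator $W(\kappa a/2)$ preserves types. It carries solutions of (\ref{beq}) to solutions of $\sum_cE_cZ_{c-a}$ and of its dual. So we may assume that $a=0$.

Let $e=[0,c]$ and $\psi_e=\mathbf G_e^{-1}Q_e$. Write $s^\vee=s(h^\vee;b^{-1})$. Then
$$W(bc)\psi_e=e^{2\pi b(s_0-s_c)}\psi_e,\qquad W(c/b)\psi_e=e^{2\pi(s_0^\vee-s_c^\vee)/b}\psi_e.$$
Divide $\psi_e$ by the plane wave
\begin{equation}\label{wave}
\exp\Bigl(2\pi i\int^x\eta\,d\xi\Bigr)\quad\text{of the line}\quad c\cdot p=s_0-s_c.
\end{equation}
The quotient has the period $ibc_2$, so it is bounded on vertical lines. The shift by $ic_2/b$ multiplies it by a positive constant, which must then be $1$. The two periods are incommensurable, so the quotient is constant.

Thus $\psi_e$ is a nonzero multiple of (\ref{wave}), and $s_0-s_c=s_0^\vee-s_c^\vee$. This holds for all interior edges, and $s=s^\vee$ at the corners of $N$. Hence $s=s^\vee$.

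\subsection{The vertices}
Let $\tau$ be a triangle at $a=0$, with sides $e,e'$ in clockwise order. In some oriented basis, $e=[0,(0,1)]$ and $e'=[0,(\ell,1)]$. In that basis $P_\tau f=0$ reads
$$f(x)=e^{-2\pi b\eta_0}\prod_{j=1}^\ell\bigl(1+e^{2\pi b(x+\mu_j)-\pi ib^2}\bigr)f(x-ib).$$
The real numbers $\eta_0,\mu_j$ depend only on $(s,m)$, so they are the same for $P_\tau^\vee$. By (\ref{Phi}) both equations have the solution
$$\varphi_\tau(x)=e^{2\pi i\eta_0x}\prod_j\Phi(x+\mu_j)^{-1}.$$
Its domain is the interior of $\frac\kappa2\tau$. At $-\infty$ it is asymptotic to the plane wave $\psi=e^{2\pi i\eta_0x}$ of $e$. At $+\infty$ it is asymptotic to the plane wave $\mathcal U_\tau\psi$ of $e'$, where
\begin{equation}\label{shear}
\mathcal U_\tau=\prod_je^{-\pi i(\hat x+\mu_j)^2-\pi i(b^2+b^{-2})/12}.
\end{equation}
The relative errors are exponentially small. So $\varphi_\tau-\psi$ has a domain which adjoins $\frac\kappa2\tau$ from outside along $\frac\kappa2e$. The same holds for $\varphi_\tau-\mathcal U_\tau\psi$ and $e'$. These statements do not depend on the basis.

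We return to the fixed basis. There $\varphi_\tau$ is an entire function, for the same reason as $Q$.

\begin{lemma}\label{model}
The components of $\varphi_\tau$ on $e$ and $e'$ are $\mathbf D_{\tau,e}\psi$ and $\mathbf D_{\tau,e'}\mathcal U_\tau\psi$.
\end{lemma}

\begin{proof}
We treat $e$; the case of $e'$ is the same. By the previous subsection the component is $k\,\mathbf D_{\tau,e}\psi$ for a constant $k$. Let $\xi$ go to infinity along this leg. Since the exponents of $\mathbf D_{\tau,e}$ point into $\tau$, we have $\mathbf D_{\tau,e}\psi/\psi\to1$ on horizontal lines.

Take $u$ inside the segment $\frac\kappa2e$. The domain of $\varphi_\tau-\psi$ shows that $\varphi_\tau/\psi\to1$ on the line $\Im x=-u_2$. So $f=(\varphi_\tau-k\,\mathbf D_{\tau,e}\psi)/\psi$ tends to $1-k$ on that line.

The numerator of $f$ is zero, or it is the component of a second leg. In the latter case (\ref{comp}) gives
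$$|f(\xi-iu)|\le C\exp\bigl(C|\xi|+C|u|+c\,\xi u\bigr),$$
where $c\ne0$ is proportional to the difference of the slopes of the two legs. So $f\to0$ on some distant horizontal line. By Lindel\"of's theorem for the half-strip between the two lines, the two limits are equal. Hence $k=1$.
\end{proof}

Subtract from $\mathbf G_\tau^{-1}Q_\tau$ the multiple of $\varphi_\tau$ with the same component on $e$. By Lemma \ref{leg} the difference is zero. So $Q_\tau$ is a multiple of $\mathbf G_\tau\varphi_\tau$. The operator $\mathbf G_\tau$ preserves types, so it respects components. Lemma \ref{model} and (\ref{beta}) now give
\begin{equation}\label{step}
\psi_{e'}=\exp\bigl(\beta_{\tau,e'}-\beta_{\tau,e}+\beta^\vee_{\tau,e'}-\beta^\vee_{\tau,e}\bigr)\,\mathcal U_\tau\psi_e.
\end{equation}

\subsection{Going around a hole}
We compose (\ref{step}) over all triangles at $a$. The factors in (\ref{shear}) commute, and we order them so as to follow the boundary of (\ref{hole}) clockwise. There are $L_a$ factors in all. Apart from its constant, each is a quantized shear. It fixes a corner of the polygon and carries one side to the next.

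Put the corner at the origin, and let the shear act for a time $\nu\in[0,1]$. The normal vector $c(\nu)$ of the line moves linearly, and the plane wave evolves as
$$c_2(\nu)^{-1/2}\exp\bigl(-\pi i\,c_1(\nu)x^2/c_2(\nu)\bigr).$$
The square root is continued through $\Im\nu<0$, where the shear operator is bounded. So $\arg c_2$ increases by $\pi$ at each change of sign of $c_2$. In a full turn there are two such changes, which give the factor $-1$. The phases (\ref{wave}) along the sides give $\exp(2\pi i\oint\eta\,d\xi)=e^{2\pi iA_a}$. Since $\psi_e\ne0$, we obtain
$$-\exp\Bigl(2\pi iA_a-\frac{\pi iL_a}{12}(b^2+b^{-2})+\Pi_a(s;b)+\Pi_a(s;b^{-1})\Bigr)=1.$$
By Theorem \ref{GV} this is (\ref{eqc}). Proposition \ref{nec} is proved. \hfill$\square$

\section{Counting the eigenvalues}\label{sec6}

Put $F_a(h)=\Re\cN_a(s(h;b))$ and $A(h)=A(h,0)$. For $c\ne a$, the derivative $-\partial A_a/\partial h_c$ is the lattice length of the edge between the regions of $a$ and $c$. The derivative $\partial A_a/\partial h_a$ is the lattice perimeter of the hole. So $dA$ is a weighted graph Laplacian with Dirichlet conditions on $\partial N$. On closed subcones it is positive definite, with eigenvalues comparable to $|h|$. The estimates of Section \ref{sec4} give
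\begin{equation}\label{approx}
F=A+O(r|h|),\qquad dF=dA+o(|h|)\qquad\text{as }|h|/r\to\infty.
\end{equation}
In particular $F$ is injective on balls of radius $c|h|$.

It remains to show that every solution of $F(h)\in(\Z+\frac12)^g$ is a simple joint eigenvalue. Fix closed cones $\cC'\subset\cC''$ in $\cC\cup\{0\}$, the second a conical neighbourhood of the first. Fix $R_0$ large.

\subsection{Small Planck constant}

\begin{lemma}\label{semi}
Let $m=0$ and let $b$ be small enough. Suppose that $h\in\cC''$, $R_0\kappa\le|h|\le3R_0\kappa$ and $F(h)\in(\Z+\frac12)^g$. Then $h$ is a simple joint eigenvalue.
\end{lemma}

\begin{proof}
Here $E$ ranges over a fixed compact set, and $H_a$ is the $\hbar$-Weyl quantization of the classical Hamiltonian. The amoeba of the classical curve has $g$ holes. By Proposition \ref{action}, the level sets are regular connected tori, and the areas $\mathcal A_a(E)$ of the holes are action variables.

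We use the regular Bohr--Sommerfeld theorem \cite[\S5]{VN}. It applies to $\hbar$-pseudodifferential operators with zero subprincipal symbols which commute microlocally near such tori. It says that the joint microlocal solutions near a torus form a space of dimension at most one. A nonzero solution exists exactly on a deformed lattice, defined modulo $O(\hbar^\infty)$, of the form
\begin{equation}\label{BS}
\mathcal A(E_k)=2\pi\hbar k+\text{const}(\hbar)+O(\hbar^2),\qquad k\in\Z^g.
\end{equation}

Apply this to the operators $\widetilde H_a$ whose symbols are cut off outside a large ball. On Gaussian coherent states centred in a smaller ball, $H_a-\widetilde H_a$ is $O(\hbar^\infty)$. Up to $O(\hbar^\infty)$, a microlocal solution is a superposition of such states. This superposition is a test vector and a joint quasimode of the $H_a$. By strong commutativity we may take each $E_k$ to be a true joint eigenvalue.

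Conversely, a true eigenvector is a microlocal solution in the ball. Its mass outside the ball is less than $1/2$, because the quadratic form of $\sum H_a$ bounds exponential moments of all coordinates. In an eigenspace of dimension two we could choose a unit vector orthogonal to the microlocal solution. It would be microlocally zero in the ball, which is impossible. So the eigenvalues are simple.

Let $h_k$ correspond to $E_k$. By Proposition \ref{nec}, $F(h_k)\in(\Z+\frac12)^g$. The derivatives of $\mathcal A_a$ in the variables $\log E_c$ are integrals over the $a$-th oval. Outside bounded neighbourhoods of the corners, two monomials dominate on the oval, up to exponentially small terms. So these derivatives differ from those of the tropical area by $O(1)$. This is a relative error $O(1/R_0)$.

By (\ref{approx}) and (\ref{BS}), a unit step in $k$ therefore changes $F(h_k)$ by the same unit vector, with an error less than $1/2$. The error is integral, so it vanishes. Thus $k\mapsto F(h_k)$ is a translation, on a ball of indices whose radius tends to infinity as $b\to0$. Some $F(h_k)$ near the centre of this ball lies within bounded distance of $F(h)$. So $F(h)=F(h_{k'})$ for a nearby $k'$, and $h=h_{k'}$ by injectivity.
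\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $h\in\cC'$ and $|h|\ge Rr$, with $R$ much larger than $R_0$. Suppose that $F(h)=n\in(\Z+\frac12)^g$. Move $m$ linearly to $0$. Then decrease $b$ until $b<1$ and $\kappa=|h|/2R_0$. Along this path $r\le|h|/2R_0$.

By (\ref{approx}) the solution of $F=n$ moves continuously and stays within $O(|h|/R_0)$ of $h$. So it stays in $\cC''$, in the range of Proposition \ref{nec}. By that proposition it is the only possible joint eigenvalue in a small neighbourhood of itself, locally uniformly along the path. By Lemma \ref{cont} its multiplicity is therefore constant along the path.

At the end of the path $b\le2R_0/R$. For $R$ large, Lemma \ref{semi} says that the multiplicity is one. Together with Proposition \ref{nec} this proves the theorem. \hfill$\square$

\section{Appendix: the classical action variables}

Consider a symplectic leaf of positive edge weights, with the bracket $\{\log X_u,\log X_v\}=\varepsilon(u,v)$. Let $K$ be the Kasteleyn matrix. The spectral curve $\Sigma$ is given by $\mathsf P(z)=\sum\sgn(a)H_az^a=0$, where $\mathsf P$ is $\det K(z)$ divided by the term of $M_0$.

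Normalize the kernel vector $\psi$ of $K(z)$ by $\psi_{\mathsf w_0}=1$ at one white vertex. Its poles in $(\C^*)^2$ form the spectral divisor. Suppose that the amoeba has $g$ holes. Then $\Sigma$ is a smooth Harnack curve, and the divisor identifies the level set of the Hamiltonians with the product of the $g$ ovals $O_a$; see \cite{KO}, \cite[\S7.3]{GK} and \cite{BCT}. The Abel map identifies this product with a real torus, whose lattice is spanned by the periods over the $O_a$.

The following fact would follow from Theorem 1.4 announced in \cite{GK}, which is proved for standard triangles in \cite{GI}. We give a direct argument.

\begin{proposition}\label{action}
These level sets are regular, and the areas $\mathcal A_a$ of the holes of the amoeba are action variables.
\end{proposition}

\begin{proof}
Let $\mathsf v$ be the Hamiltonian vector field of $\mathsf P$ on $\Sigma$, for the form $d\log z_1\wedge d\log z_2$. Fix $z_0\in\Sigma$, and regard $\mathsf P(z_0)$ as a function on the leaf. We claim that under its flow the points $d_j$ of the divisor satisfy
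\begin{equation}\label{abel}
\sum_j\varpi(\dot d_j)=\pm\varpi(\mathsf v(z_0))
\end{equation}
for every holomorphic differential $\varpi$, with a fixed sign.

Granting this, note that the variation of $\mathcal A_a$ is $\pm\oint_{O_a}\delta\mathsf P\,d\nu$, where $\nu$ is the time along $\mathsf v$. So the flow of $\mathcal A_a$ moves the Abel image with velocity $\pm\oint_{O_a}\varpi$. These $g$ flows then define a free transitive action of $\R^g/\Z^g$ on the level set, which is the assertion.

By continuity it is enough to prove (\ref{abel}) for generic weights and generic $z_0$. Rescale so that $z_0=(1,1)$. The flow changes $\log X_u$ at the rate $\varepsilon(u,J)$, where $J_{\mathsf e}=K_{\mathsf e}\,\partial\mathsf P(z_0)/\partial K_{\mathsf e}$. The adjugate of $K(z_0)$ has rank one, so after a gauge transformation $K=J$. Since $J$ is a cycle, $K_{\mathsf e}=\mathsf t_l-\mathsf t_r$ for a function $\mathsf t$ on the faces of the universal cover. The additive periods of $\mathsf t$ are, up to a common sign, the logarithmic components of $\mathsf v(z_0)$.

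By (\ref{forms}) we may use the rate $\langle u,J\rangle$ instead. This only adds a translation of $\Sigma$ in $(\C^*)^2$. Computing at each black vertex, we find that up to sign and gauge the flow is now
$$\dot K_{\mathsf e}=K_{\mathsf e}(\mathsf t_l+\mathsf t_r).$$
As in Lemma \ref{trig}, let $F$ be the quasiperiodic primitive of $\psi_{\mathsf w}(\mathsf t_l-\mathsf t_r)$, so that $F=\alpha_{\mathsf w}+\psi_{\mathsf w}\mathsf t$ around $\mathsf w$. Around a black vertex,
$$\sum_{\mathsf e}(\dot K_{\mathsf e}\psi_{\mathsf w}+K_{\mathsf e}\alpha_{\mathsf w})=\sum_{\mathsf e}(\mathsf t_lF_l-\mathsf t_rF_r)=0.$$
Adding an infinitesimal multiple of $\alpha$ to $\psi$ changes the multiplier by a factor independent of $z$, which is the translation of $\Sigma$. Hence $\dot\psi_{\mathsf w}=\alpha_{\mathsf w}-\alpha_{\mathsf w_0}\psi_{\mathsf w}$.

We find the poles of the meromorphic function $\alpha_{\mathsf w_0}$ on $\Sigma$. At $d_j$, take $\mathsf w$ for which $\psi_{\mathsf w}$ has a pole. Then $\alpha_{\mathsf w}/\psi_{\mathsf w}$ is regular, so $\alpha_{\mathsf w_0}\varpi$ has residue $-\varpi(\dot d_j)$.

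The function $F$ is a sum along a period, divided by the multiplier minus one. So it has one more pole in $(\C^*)^2$, at $z_0$, where $\psi=1$. The principal part there is $\pm1/\nu$, which gives the residue $\pm\varpi(\mathsf v(z_0))$.

At a point at infinity, compute $F$ by summing along a periodic path in a direction in which $\psi$ decays. Take $\mathsf w$ on the path at which $\psi_{\mathsf w}$ has the lowest order. Then $\alpha_{\mathsf w}/\psi_{\mathsf w}$ is regular. So is $\dot\psi_{\mathsf w}/\psi_{\mathsf w}$, since the orders at infinity are locally constant for generic weights. Hence $\alpha_{\mathsf w_0}$ is regular there. The residue theorem now gives (\ref{abel}).
\end{proof}

\end{document}
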